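\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\meg}{\geqslant}
\newcommand{\mik}{\leqslant}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[A trichotomy for distortion]{A trichotomy for the distortion of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every infinite dimensional Banach space contains $\ell_1$, an asymptotic $c_0$ subspace, or an arbitrarily distortable subspace. In particular, a space of finite cotype which does not contain $\ell_1$ has an arbitrarily distortable subspace.
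\end{abstract}

\maketitle

\section{Introduction}
Gowers' $c_0$ theorem \cite{G} asserts that a real Lipschitz function on the unit sphere of $c_0$ is almost constant on the sphere of some infinite dimensional subspace. Its finite forms were studied by Ojeda-Aristizabal \cite{Oj} and by Tyros \cite{Ty}, who obtained primitive recursive bounds. The question behind these results is which spaces enjoy stability of this kind. For equivalent norms, and with an arbitrarily small error, the answer follows from the work of James \cite{J}, Milman \cite{Mi}, and Odell and Schlumprecht \cite{OS}: they are the spaces in which every subspace contains $\ell_1$ or $c_0$. This paper concerns the isomorphic form of the question, where norms are only required to stabilize up to a fixed multiplicative constant.

We begin with some terminology. All Banach spaces are real and infinite dimensional, and a \emph{subspace} is closed and infinite dimensional. A space $X$ is \emph{$\lambda$-distortable} if it has an equivalent norm $|\cdot|$ such that every subspace contains unit vectors $y,z$ with $|y|\meg\lambda|z|$. It is \emph{distortable} if this holds for some $\lambda>1$, and \emph{arbitrarily distortable} if it holds for every $\lambda$. It has \emph{bounded distortion} if, for some $\lambda$, none of its subspaces is $\lambda$-distortable.

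Let $1\mik p\mik\infty$. A basis is \emph{asymptotic $\ell_p$} if there is $C\meg1$ such that for every $m$ there is $n$ with the following property: all successive vectors $x_1,\dots,x_m$ supported after $n$ satisfy
\begin{equation}\label{eq_asym}
C^{-1}\Big(\sum_{l=1}^m\|x_l\|^p\Big)^{1/p}\mik\Big\|\sum_{l=1}^m x_l\Big\|\mik C\Big(\sum_{l=1}^m\|x_l\|^p\Big)^{1/p}.
\end{equation}
For $p=\infty$ the $\ell_p$-sums are replaced by maxima, and the basis is called \emph{asymptotic $c_0$}. Our main result is the following.

\begin{thm}\label{main}
Every Banach space has a subspace of at least one of the following kinds:
\begin{enumerate}
\item[(i)] a subspace isomorphic to $\ell_1$;
\item[(ii)] a subspace with an unconditional asymptotic $c_0$ basis;
\item[(iii)] an arbitrarily distortable subspace.
\end{enumerate}
\end{thm}

Schlumprecht \cite{S} constructed the first arbitrarily distortable space and asked whether every distortable space is arbitrarily distortable; see also \cite[Problem 11]{DLT}. Milman and Tomczak-Jaegermann \cite{MT} showed that a space of bounded distortion contains an asymptotic $\ell_p$ subspace for some $1\mik p\mik\infty$. Building on \cite{OS}, Maurey \cite{Ma} and Tomczak-Jaegermann \cite{TJ} proved that every space of nontrivial type has an arbitrarily distortable subspace. These results do not reach spaces in which every subspace contains the $\ell_1^n$ uniformly. For asymptotic $\ell_1$ spaces, partial results were obtained in \cite{AO,OT,OTW,P}. Theorem \ref{main} settles all the cases $p<\infty$, with no assumption on the type of the space or on the form of its norm.

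\begin{cor}\label{cor_main}
Let $X$ be a Banach space which has finite cotype, or which has an asymptotic $\ell_p$ basis for some $p<\infty$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has a distortable subspace.
\item[(b)] $X$ has an arbitrarily distortable subspace.
\item[(c)] Some subspace of $X$ contains no isomorphic copy of $\ell_1$.
\end{enumerate}
\end{cor}

Our second result is the criterion from which the distortions come. For a vector or functional $x$ and a set $A$ of coordinates, $P_Ax$ denotes the restriction of $x$ to $A$. A basis satisfies a \emph{lower $q$-estimate} if there is $K$ such that $(\sum_j\|x_j\|^q)^{1/q}\mik K\|\sum_j x_j\|$ for all disjointly supported vectors $x_j$. A sequence $(u_j)$ of unit vectors is an \emph{$M$-$\ell_1$ sequence} if $\sum_j|b_j|\mik M\|\sum_j b_ju_j\|$ for all finite sequences of scalars $(b_j)$.

We call a basis \emph{$\ell_1$-homogeneous} if for every $M\meg1$ there is $H(M)\meg 1$ with the following property. If $I_1<\dots<I_k$ are finite intervals and there is an $M$-$\ell_1$ sequence $(u_j)_{j=1}^k$ with $u_j$ supported in $I_j$, then
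\[\sum_{j=1}^k\|P_{I_j}x\|\mik H(M)\|x\|\quad\text{for every vector }x.\]

\begin{thm}\label{criterion}
Let $X$ be a Banach space which does not contain $\ell_1$. Suppose that $X$ has an unconditional $\ell_1$-homogeneous basis satisfying a lower $q$-estimate for some $q<\infty$. Then $X$ is arbitrarily distortable.
\end{thm}

The proof of Theorem \ref{criterion} rests on the notion of an orbit, introduced in Section \ref{sec_orbits}. To a functional $f$ and a coordinate $i$ we attach a decreasing sequence of integers. Each step measures how small $f$ is on an interval ending at $i$, and uses the outcome as the position for the next step. Two functionals which act on the same vector have nearly equal orbits at most coordinates. On the other hand, two rounds of averaging, similar to the rapidly increasing sequences of \cite{S,OS}, steer the orbits into a prescribed window in any block subspace. The proof is self-contained.

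To deduce Theorem \ref{main} we show that bounded distortion itself supplies the hypotheses of Theorem \ref{criterion}. The lower estimate is obtained in Section \ref{sec_lower} by a transfinite sequence of renormings, followed by an index argument in the style of Bourgain \cite{B}. Homogeneity is obtained in Section \ref{sec_hom}. That section reworks ideas of Odell, Tomczak-Jaegermann and Wagner \cite{OTW} and of Pelczar \cite{P}.

\section{Background Material}
We write $\nn=\{1,2,\dots\}$. Intervals are intervals of integers.

\subsection{Block subspaces and bounded distortion}
Let $X$ have a basis. A \emph{block subspace} is the linear span (not closed) of an infinite sequence of successive nonzero vectors with finite supports and rational coordinates. Every subspace contains an arbitrarily small perturbation of a block subspace. A basis is \emph{$1$-unconditional} if the norm is invariant under changes of signs. In that case the maps $P_A$ are contractions on both $X$ and $X^*$. We use the following known results.

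\begin{thm}[\cite{MT}, \cite{TJ}]\label{known}
A Banach space of bounded distortion contains an asymptotic $\ell_p$ basic sequence for some $1\mik p\mik\infty$. It also contains an unconditional basic sequence.
\end{thm}

\begin{lem}\label{reduction}
Suppose that a Banach space has no arbitrarily distortable subspace. Then it has a subspace which, under an equivalent norm $\|\cdot\|$, has a $1$-unconditional asymptotic $\ell_p$ basis for some $1\mik p\mik\infty$ and satisfies the following for some $D\meg1$.
\begin{enumerate}
\item[(S)] For every block subspace $Y$ and every norm $N$ on $Y$ equivalent to $\|\cdot\|$, there are a block subspace $Z\subseteq Y$ and $\rho>0$ such that $\rho\|x\|\mik N(x)\mik D\rho\|x\|$ for all $x\in Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Some subspace has bounded distortion. Otherwise there are subspaces $X_1\supseteq X_2\supseteq\cdots$ with $X_n$ being $n$-distortable, and a basic sequence with $x_n\in X_n$ spans an arbitrarily distortable space. Apply the two parts of Theorem \ref{known} in turn. After a perturbation we obtain a basic sequence which is both unconditional and asymptotic $\ell_p$, and we renorm its span to make it $1$-unconditional. Bounded distortion is an isomorphic invariant, since two norms can be stabilized one after the other. It yields (S) by another perturbation.
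\end{proof}

\subsection{Families of finite sets}
By a \emph{family} we mean a nonempty collection $\cF$ of finite subsets of $\nn$ which is closed under taking subsets and does not contain all the initial segments of any infinite set. The \emph{rank} of $F\in\cF$ is the countable ordinal
\[r_\cF(F)=\sup\{r_\cF(F\cup\{n\})+1:\ n>F,\ F\cup\{n\}\in\cF\},\]
and $r(\cF)=r_\cF(\emptyset)$. The following properties are standard, and follow by induction on the rank.

\begin{fact}\label{ranks}
\begin{enumerate}
\item[(i)] The rank of a finite union of families is the largest of their ranks.
\item[(ii)] If $F'\subseteq F\in\cF$, then $r_\cF(F')\meg r_\cF(F)$.
\item[(iii)] If $r_\cF(F)=\xi+\zeta$, then $\{G>F: F\cup G\in\cF,\ r_\cF(F\cup G)\meg\xi\}$ is a family of rank $\zeta$.
\end{enumerate}
\end{fact}

For $a\in\nn$ we set
\[\cF^a=\{\emptyset\}\cup\{G:\ \{b\}\cup G\in\cF\text{ for some }b\mik a\text{ with }b<G\}.\]
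By Fact \ref{ranks}(i), we have $r(\cF^a)<r(\cF)$ whenever $r(\cF)>0$. For every countable ordinal $\beta$ there is a family whose restriction to each infinite subset of $\nn$ has rank at least $\beta$. The Schreier family of order $\beta$ is one such family \cite{AA}.

A sequence of vectors $x_1,\dots,x_k$ is \emph{$\cF$-admissible} if there is $\{a_1<\dots<a_k\}\in\cF$ such that $\supp(x_j)\subseteq(a_j,a_{j+1}]$ for all $j$, where $a_{k+1}=\infty$. Subsequences of admissible sequences are admissible. In particular, zero vectors may be deleted.

Let $Y_1\supseteq Y_2\supseteq\cdots$ be block subspaces. A \emph{diagonal subspace} of $(Y_a)$ is a block subspace $Z$ with block basis $(z_n)$ such that $z_n\in Y_{\nu_n}$, where $\nu_1=1$ and $\nu_{n+1}=\max\supp(z_n)$. The next fact is immediate from the definitions.

\begin{fact}\label{diagonal}
With this notation, the span of $(z_i)_{i\meg n}$ lies in $Y_{\nu_n}$. Moreover, let $x_1,\dots,x_k$ be an $\cF$-admissible sequence in $Z$ with $x_1\neq0$, and let $z_{n^*}$ be the last basis vector occurring in $x_1$. Then $x_2,\dots,x_k$ is $\cF^{\nu_n}$-admissible for every $n>n^*$.
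\end{fact}

We also need two combinatorial lemmas. The second is an ordinal form of Pt\'ak's lemma, and its proof uses repeated averages as in \cite{AMT}.

\begin{lem}\label{cutting}
Let $\cF$ be a family with $r(\cF)<\omega^\beta k$, where $k\in\nn$. Then there is a family $\cG$ with $r(\cG)\mik\omega^\beta$ such that every member of $\cF$ is a union of at most $k$ successive members of $\cG$.
\end{lem}
\begin{proof}
For $F\in\cF$ let $j(F)<k$ be defined by $\omega^\beta j(F)\mik r_\cF(F)<\omega^\beta(j(F)+1)$. Let $\cG$ consist of $\emptyset$ and of all nonempty $G$ for which there is $F<G$ with $F\cup G\in\cF$ and $j(F\cup\{\min G\})=j(F\cup G)$.

Suppose that $F$ witnesses $G\in\cG$ and that $\emptyset\neq G'\subseteq G$. By Fact \ref{ranks}(ii), the set $F\cup(G\cap[1,\min G'))$ witnesses $G'\in\cG$. So $\cG$ is a family. Given $\min G=a$, there are only finitely many possible witnesses. Hence Fact \ref{ranks}(i) and (iii) give $r_\cG(\{a\})<\omega^\beta$, and so $r(\cG)\mik\omega^\beta$. Finally, $j$ is nonincreasing along the initial segments of a member of $\cF$, and we cut the member where $j$ drops.
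\end{proof}

\begin{lem}\label{ptak}
Let $\cA$ and $\cF$ be families with $r(\cF)<\omega^\beta\mik r(\cA)$, and let $\delta>0$. Then there are $\{a_1<\dots<a_\ell\}\in\cA$ and nonnegative numbers $b_1,\dots,b_\ell$ with sum $1$ such that, setting $a_0=0$,
\[\sum\big\{b_l:\ F\cap(a_{l-1},a_l]\neq\emptyset\big\}\mik\delta\quad\text{for every }F\in\cF.\]
\end{lem}
\begin{proof}
We use induction on $\beta$. If $\beta=0$, then $\cF=\{\emptyset\}$ and any singleton of $\cA$ works. If $\beta>0$, there are $\gamma<\beta$ and $k\in\nn$ with $r(\cF)<\omega^\gamma k$. By Lemma \ref{cutting}, after dividing $\delta$ by $k$, we may assume that $r(\cF)\mik\omega^\gamma$.

Fix an integer $n\meg2/\delta$. We choose sets $A_1<\dots<A_n$ with $r_\cA(A_1\cup\dots\cup A_t)\meg\omega^\gamma(n-t)$, together with weights on each of them. At step $t$, let $A=A_1\cup\dots\cup A_{t-1}$. By Fact \ref{ranks}(iii), the family
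\[\{G>A:\ A\cup G\in\cA,\ r_\cA(A\cup G)\meg\omega^\gamma(n-t)\}\]
has rank at least $\omega^\gamma$. We apply the inductive assumption, with $\delta/2$, to this family and to $\cF^{\max A}$ (to $\{\emptyset\}$ if $t=1$).

Now take $A_1\cup\dots\cup A_n$, with all weights divided by $n$. Let $F\in\cF$, and let $t$ be least with $\min F\mik\max A_t$; if there is no such $t$, the sum is zero. The sets before $A_t$ contribute nothing, $A_t$ contributes at most $1/n$, and each later set contributes at most $\delta/(2n)$.
\end{proof}

\section{Orbits and Robustness}\label{sec_orbits}
In this section and the next, $X$ is as in Theorem \ref{criterion}. The hypotheses and the conclusion of that theorem are invariant under renorming. So we may make the basis $1$-unconditional, and then replace the norm by $\sup(\sum_j\|P_{A_j}x\|^q)^{1/q}$, the supremum being over disjoint sets $A_j$. Thus we assume that the basis is $1$-unconditional and that
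\begin{equation}\label{eq_lower}
\|P_Ax\|^q+\|P_{\nn\setminus A}x\|^q\mik\|x\|^q\quad\text{for all }x\text{ and }A.
\end{equation}
Let $B^*$ be the set of finitely supported functionals of norm at most $1$. We set
\[\ee_0=1\quad\text{and}\quad\ee_{k+1}=\frac{\ee_k}{2H(1/\ee_k)}.\]
In particular, $\ee_{k+1}\mik\ee_k/2$. Homogeneity will be used only in the following form.

\begin{fact}\label{hom}
Let $f\in B^*$, and let $I_1<\dots<I_\ell$ be intervals with $\|P_{I_j}f\|>\ee_k$ for all $j$. Then $\sum_j\|P_{I_j}x\|\mik H(1/\ee_k)\|x\|$ for every $x$.
\end{fact}

Indeed, choose unit vectors $u_j$ supported in $I_j$ with $f(u_j)>\ee_k$. By unconditionality they form a $(1/\ee_k)$-$\ell_1$ sequence.

\begin{defn}
Let $f\in B^*$ and $i\in\nn$. For $1\mik d\mik i$ we set
\[g_{f,i}(d)=\max\big\{k:\ 0\mik k<d\ \text{ and }\ \|P_{[d-k,\,i]}f\|\mik\ee_k\big\}.\]
The \emph{orbit} $O(f,i)$ is the set $\{d_0>d_1>\dots\}$, where $d_0=i$ and $d_{t+1}=g_{f,i}(d_t)$ until the value $0$ is reached.
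\end{defn}

For $f,h\in B^*$ and $c\in\nn$, let $G_c(f,h)$ be the set of those $i$ for which there are $k\meg c$ and $a\mik i$ such that
\begin{equation}\label{eq_bad}
\|P_{[a,i]}f\|>\ee_k\quad\text{and}\quad\|P_{[a,i]}h\|\mik\ee_{k+1}.
\end{equation}
The next lemma expresses the robustness of orbits.

\begin{lem}\label{robust}
Let $f,h\in B^*$ and $c\in\nn$.
\begin{enumerate}
\item[(i)] $\|P_{G_c(f,h)}h\|\mik\ee_c$.
\item[(ii)] If $i\notin G_c(f,h)\cup G_c(h,f)$, then every element of $O(f,i)$ greater than $c$ is within distance $1$ of an element of $O(h,i)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Fix $k\meg c$, and let $G^k$ be the set of $i\in\supp(h)$ satisfying \eqref{eq_bad} for this $k$ and some $a$. Take the largest $i\in G^k$ and an interval $[a,i]$ as in \eqref{eq_bad}. Then take the largest element of $G^k$ below $a$, and continue. This covers $G^k$ by disjoint intervals $I_j$, each satisfying \eqref{eq_bad}. By Fact \ref{hom}, for every $x$ we have
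\[\sum_j|h(P_{I_j}x)|\mik\ee_{k+1}\sum_j\|P_{I_j}x\|\mik\ee_{k+1}H(1/\ee_k)\|x\|=\frac{\ee_k}{2}\|x\|.\]
Hence $\|P_{G^k}h\|\mik\ee_k/2$, and we sum over $k\meg c$.

(ii) Let $(d_t)$ and $(d'_t)$ enumerate $O(f,i)$ and $O(h,i)$. We show by induction that if $d_t>c$, then $d_t'$ is defined and $|d_t-d'_t|\mik1$. This is clear for $t=0$.

Suppose that $d_{t+1}>c$ and put $k=d_{t+1}-1\meg c$. Then $d_t>c$, so $|d_t-d_t'|\mik1$. By the definition of $d_{t+1}$, the number $a=d_t-k-1$ is positive and $\|P_{[a,i]}f\|\mik\ee_{k+1}$. Since $i\notin G_c(h,f)$, we get $\|P_{[a,i]}h\|\mik\ee_k$. As $d_t'-k\meg a\meg1$, it follows that $k<d'_t$ and $\|P_{[d'_t-k,\,i]}h\|\mik\ee_k$. Therefore $d'_{t+1}\meg k=d_{t+1}-1$. If $d'_{t+1}>d_{t+1}$, the same argument with $f$ and $h$ interchanged gives $d_{t+1}\meg d'_{t+1}-1$.
\end{proof}

A \emph{pair} is a couple $(x,f)$, where $x$ is a finitely supported unit vector, $f\in B^*$ and $f(x)=1$. It is \emph{in $Y$} if $x\in Y$, and \emph{after $N$} if both $x$ and $f$ are supported in $(N,\infty)$. By unconditionality, $\mu_{x,f}(A)=f(P_Ax)$ defines a probability measure on $\nn$. We have
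\begin{equation}\label{eq_mass}
\mu_{x,f}(A)\mik\|P_Af\|\qquad\text{and}\qquad\|P_Ax\|\mik\big(q\,\mu_{x,f}(A)\big)^{1/q}.
\end{equation}
The first inequality is clear. The second holds because \eqref{eq_lower} gives
\[\|P_Ax\|^q\mik1-\big(1-\mu_{x,f}(A)\big)^q\mik q\,\mu_{x,f}(A).\]
For an interval $W$ we set
\[w_{x,f}(W)=\mu_{x,f}\big(\{i:\ O(f,i)\cap W\neq\emptyset\}\big).\]

\begin{lem}\label{windows}
Let $(x,f)$ be a pair after $N$, let $c\in\nn$, and let $W_1,\dots,W_\ell$ be disjoint subintervals of $[c,N]$. Then $\sum_{j=1}^\ell w_{x,f}(W_j)\mik1+\ell\ee_c$.
\end{lem}
\begin{proof}
The set $A=\{i:\|P_{[1,i]}f\|\mik\ee_c\}$ is a finite initial interval, so $\mu_{x,f}(A)\mik\ee_c$. Let $i\notin A$, let $d\in O(f,i)\cap[c,N]$, and put $k=g_{f,i}(d)$. Since $f$ is supported after $N$, we have
\[\ee_k\meg\|P_{[d-k,\,i]}f\|=\|P_{[1,i]}f\|>\ee_c,\]
so $k<c$. Thus for $i\notin A$ the orbit meets at most one of the $W_j$.
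\end{proof}

\section{Proof of Theorem \ref{criterion}}
Let $L\in\nn$ and $\eta>0$. We say that a block subspace $Y$ \emph{avoids $L$ up to $\eta$} if for every $N\meg L$ there is a pair $(x,f)$ in $Y$ after $N$ with $w_{x,f}([L,N])\mik\eta$. This property is preserved when $L$ or $\eta$ increases.

\begin{lem}\label{avoid1}
For every block subspace $Y$ and every $\eta>0$ there is $L$ such that $Y$ avoids $L$ up to $\eta$.
\end{lem}
\begin{proof}
Suppose not. Fix $c$ with $\ee_c<\eta/2$ and an integer $\ell>2/\eta$. We can find $c=L_1\mik N_1<L_2\mik N_2<\dots<L_\ell\mik N_\ell$ such that every pair $(x,f)$ in $Y$ after $N_j$ has $w_{x,f}([L_j,N_j])>\eta$. Applying Lemma \ref{windows} to any pair in $Y$ after $N_\ell$, we get $\ell\eta<1+\ell\ee_c$. This is a contradiction.
\end{proof}

The next lemma is the averaging step. Its constants do not depend on the subspace.

\begin{lem}\label{average}
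For every $n\in\nn$ and $0<\eta\mik1$ there are $\eta'>0$ and $n'\meg n$ with the following property. If $L\meg n'$ and a block subspace $Y$ avoids $L$ up to $\eta'$, then for every $N$ there is a pair $(y,h)$ in $Y$ after $N$ with $w_{y,h}([n,L])\meg1-\eta$.
\end{lem}
\begin{proof}
Put $M=2H(1/\ee_n)/\eta$. Choose $n'\meg n$ and $\eta'>0$ so that the number
\[\kappa=\ee_{n'}+\big(q(\ee_{n'}+\eta')\big)^{1/q}\]
satisfies $(M+1)\kappa\mik\eta/2$. Let $L$, $Y$ and $N$ be given, and set $N_1=\max(N,L)$. Inductively choose a pair $(x_j,f_j)$ in $Y$ after $N_j$ with $w_{x_j,f_j}([L,N_j])\mik\eta'$, and set $N_{j+1}=\max\supp(x_j)+n+1$. Let $R_j$ be the smallest interval containing $\supp(x_j)$.

Consider the numbers
\[\sigma_\ell=\max\Big\{\sum_{j=1}^\ell b_j:\ \Big\|\sum_{j=1}^\ell b_jx_j\Big\|\mik1\Big\}.\]
We have $\sigma_1=1$ and $\sigma_{\ell+1}\mik\sigma_\ell+1$. The sequence is unbounded because $X$ does not contain $\ell_1$. Fix $\ell$ such that $\sigma=\sigma_\ell$ lies in $[M,M+1]$, and let $y=\sum_{j\mik\ell}b_jx_j$ attain the maximum. Then $b_j\meg0$ and $\|y\|=1$. By the Hahn--Banach theorem and unconditionality, there is $h\in B^*$ supported in $R_1\cup\dots\cup R_\ell$ with $h(x_j)=1/\sigma$ for all $j\mik\ell$. So $(y,h)$ is a pair in $Y$ after $N$. Write $\mu=\mu_{y,h}$.

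We discard two sets of coordinates. First, let $J=\{j\mik\ell:\|P_{R_j}h\|>\ee_n\}$. By Fact \ref{hom} we have $\sum_{j\in J}b_j\mik H(1/\ee_n)$. Hence
\[\mu\Big(\bigcup_{j\in J}R_j\Big)=\frac1\sigma\sum_{j\in J}b_j\mik\frac\eta2.\]
Second, for $j\mik\ell$ set
\begin{align*}
B_j&=R_j\cap G_{n'}(f_j,h),\\
B'_j&=R_j\cap\big(G_{n'}(h,f_j)\cup\{i: O(f_j,i)\cap[L,N_j]\neq\emptyset\}\big).
\end{align*}
Lemma \ref{robust}(i) gives $\|P_{B_j}h\|\mik\ee_{n'}$ and $\mu_{x_j,f_j}(B_j')\mik\ee_{n'}+\eta'$. By \eqref{eq_mass},
\[\mu(B_j\cup B_j')\mik b_j\big(\|P_{B_j}h\|+\|P_{B'_j}x_j\|\big)\mik b_j\kappa.\]
So these sets have total measure at most $\sigma\kappa\mik\eta/2$.

It remains to show that $O(h,i)$ meets $[n,L]$ whenever $j\notin J$ and $i\in R_j\setminus(B_j\cup B_j')$. Since $i>L$, there is a smallest element $d$ of $O(h,i)$ greater than $L$. By Lemma \ref{robust}(ii), it is within distance $1$ of some $d'\in O(f_j,i)$. Then $d'\meg L$, so $d'>N_j$ and therefore $d\meg N_j$. It follows that $d>n$ and that the interval $[d-n,i]$ meets no $R_{j'}$ with $j'\neq j$. Hence
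\[\|P_{[d-n,\,i]}h\|\mik\|P_{R_j}h\|\mik\ee_n,\]
and so $g_{h,i}(d)\meg n$. By the choice of $d$ we also have $g_{h,i}(d)\mik L$, as required.
\end{proof}

One application of Lemma \ref{average} makes Lemma \ref{avoid1} uniform.

\begin{lem}\label{avoid2}
For every $c\in\nn$, every block subspace avoids $c$ up to $3\ee_c$.
\end{lem}
\begin{proof}
Let $Y$ be a block subspace and let $N\meg c$. Take $\eta'$ and $n'$ from Lemma \ref{average} for $n=N+1$ and $\eta=\ee_c$. By Lemma \ref{avoid1}, $Y$ avoids some $L\meg n'$ up to $\eta'$. So there is a pair $(y,h)$ in $Y$ after $L$ with $w_{y,h}([N+1,L])\meg1-\ee_c$. Lemma \ref{windows}, applied to $[c,N]$ and $[N+1,L]$, gives $w_{y,h}([c,N])\mik3\ee_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Fix $c\in\nn$. Take $\eta'$ and $n'$ from Lemma \ref{average} for $n=c+1$ and $\eta=1/2$, and fix $L\meg n'$ with $3\ee_L\mik\eta'$. For $f\in B^*$ let $A(f)$ be the set of $i$ such that $O(f,i)$ meets $[c+1,L]$. We define an equivalent norm on $X$ by
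\[|x|=\ee_c\|x\|+\sup_{f\in B^*}\big|f(P_{A(f)}x)\big|.\]

Let $Y$ be a block subspace. By Lemma \ref{avoid2}, it avoids $L$ up to $\eta'$. So Lemma \ref{average} provides a unit vector $y\in Y$ with $|y|\meg1/2$.

By Lemma \ref{avoid2} again, there is a pair $(z,h)$ in $Y$ with $w_{z,h}([c,L+1])\mik3\ee_c$. Let $f\in B^*$ and put $A=A(f)\setminus G_c(h,f)$. By Lemma \ref{robust}(ii), every $i\in A$ either lies in $G_c(f,h)$ or has an orbit $O(h,i)$ meeting $[c,L+1]$. Hence $\mu_{z,h}(A)\mik4\ee_c$. Lemma \ref{robust}(i) and \eqref{eq_mass} now give
\[\big|f(P_{A(f)}z)\big|\mik\|P_{G_c(h,f)}f\|+\|P_Az\|\mik\ee_c+(4q\ee_c)^{1/q}.\]
Therefore $|z|\mik2\ee_c+(4q\ee_c)^{1/q}$, and this bound tends to $0$ as $c\to\infty$. A perturbation argument passes from block subspaces to arbitrary subspaces, and so $X$ is arbitrarily distortable.
\end{proof}

\section{Lower Estimates}\label{sec_lower}
In this section $X$ has a $1$-unconditional basis which is asymptotic $\ell_p$ with constant $C$, where $p<\infty$, and $X$ satisfies (S) with constant $D$. We put $s=2p$.

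Let $\cF$ be a family and $\delta>0$. A norm $N$ on a block subspace $Y$ is \emph{$(\cF,\delta)$-concave} if the following hold.
\begin{enumerate}
\item[(a)] It is $1$-unconditional with respect to the block basis of $Y$, and satisfies $\|x\|\mik N(x)\mik D\|x\|$ for all $x\in Y$.
\item[(b)] For every $\cF$-admissible sequence $x_1,\dots,x_k$ in $Y$ and every $A\subseteq[1,k]$,
\[N\Big(\sum_{j\in A}x_j\Big)^s+N\Big(\sum_{j\notin A}x_j\Big)^s\mik(1+\delta)^sN\Big(\sum_{j=1}^kx_j\Big)^s.\]
\end{enumerate}
The constant in (b) is close to $1$ and the constant in (a) is fixed. This is what allows the following induction to pass through limit ordinals.

\begin{lem}\label{concave}
For every family $\cF$ and every $\delta>0$, every block subspace contains a block subspace which carries an $(\cF,\delta)$-concave norm.
\end{lem}
\begin{proof}
We use induction on $r(\cF)$. If $r(\cF)=0$, the original norm works. Suppose that $r(\cF)>0$. Choose $J\in\nn$ with $4C^2D^2/J\mik\delta/4$. Then choose $m\in\nn$ so large that $\eta=m^{1/s-1/p}$ satisfies $2^{J+1}\eta\mik\delta/4$.

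By the inductive assumption, the given block subspace contains block subspaces $Y_1\supseteq Y_2\supseteq\cdots$ such that $Y_a$ carries an $(\cF^a,\delta/2)$-concave norm. Let $Z$ be a diagonal subspace, with basis $(z_n)$ supported so far out that \eqref{eq_asym} holds in $Z$ for this $m$. Let $N_n$ be the norm of $Y_{\nu_n}$, restricted to the span of $(z_i)_{i\meg n}$.

\smallskip
\emph{Step 1: the new norm.} An \emph{atom} is a vector $u=\eta\sum_{l=1}^m u_l$, where for some $n_1<\dots<n_{m+1}$ each $u_l$ lies in the span of $\{z_i:n_l\mik i<n_{l+1}\}$ and
\[\sum_{l=1}^mN_{n_l}(u_l)^s\mik1.\]
By \eqref{eq_asym} and H\"older's inequality, every atom has norm at most $C$. Let $V$ be the convex hull of the atoms. For $R\meg1$ and $x\in Z$ set
\[K_R(x)=\inf\{\tau+R\|v\|:\ x=\tau u+v,\ \tau\meg0,\ u\in V,\ v\in Z\}.\]
This is a norm on $Z$, it is $1$-unconditional with respect to $(z_n)$, and $\|x\|/C\mik K_R(x)\mik R\|x\|$. We define
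\[N=\frac1J\sum_{j=1}^JK_{2^j}.\]

Every block subspace of $Z$ contains an atom $u$ with $\|u\|\meg1/(CD)$: take successive vectors $u_l$ of norm $m^{-1/s}/D$ and use \eqref{eq_asym}. Such an atom satisfies $K_{2^J}(u)\mik1\mik CD\|u\|$. Hence (S), applied to $K_{2^J}$, gives a block subspace $Z'\subseteq Z$ such that
\begin{equation}\label{eq_top}
K_{2^J}(x)\mik CD^2\|x\|\mik C^2D^2N(x)\quad\text{for all }x\in Z'.
\end{equation}
By (S) again, a multiple of $N$ satisfies (a) on some block subspace of $Z'$. So it suffices to prove (b) for $N$ on $Z'$.

\smallskip
\emph{Step 2: splitting an atom.} Fix an $\cF$-admissible sequence $x_1,\dots,x_k$ of nonzero vectors in $Z'$, and a set $A\subseteq[1,k]$. Let $Q_j$ be the coordinate projection of $Z$ onto the span of those $z_i$ which occur in $x_j$. Put $Q=\sum_{j\in A}Q_j$ and $Q'=\sum_{j\notin A}Q_j$, and let $z_{n^*}$ be the last basis vector occurring in $x_1$.

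Let $u=\eta\sum_l u_l$ be an atom. We claim that
\begin{equation}\label{eq_child}
N_{n_l}(Qu_l)^s+N_{n_l}(Q'u_l)^s\mik(1+\delta/2)^sN_{n_l}(u_l)^s
\end{equation}
for all but at most one $l$. If $n_{l+1}\mik n^*+1$, then one of $Qu_l$ and $Q'u_l$ is zero, and \eqref{eq_child} is clear. If $n_l>n^*$, then $Q_1u_l=0$, and the sequence $Q_2u_l,\dots,Q_ku_l$ is $\cF^{\nu_{n_l}}$-admissible by Fact \ref{diagonal}. So \eqref{eq_child} follows from properties (a) and (b) of $N_{n_l}$. At most one $l$ falls under neither case, which proves the claim.

The exceptional $l$ contributes to $u$ a vector of norm at most $\eta$. Consequently $Qu=\alpha u'+v'$ and $Q'u=\beta u''+v''$, where $u'$ and $u''$ are atoms, $\|v'\|,\|v''\|\mik\eta$, and $\alpha,\beta\meg0$ satisfy $\alpha^s+\beta^s\mik(1+\delta/2)^s$. Consider the seminorm
\[\Psi_R(x)=\big(K_R(Qx)^s+K_R(Q'x)^s\big)^{1/s}.\]
For $1\mik R\mik2^J$ we obtain $\Psi_R(u)\mik1+\delta/2+2R\eta\mik1+3\delta/4$. By convexity this holds for all $u\in V$. We also have $\Psi_R(v)\mik2R\|v\|$ for all $v\in Z$.

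\smallskip
\emph{Step 3: averaging over $R$.} Let $x=\sum_jx_j$ and $2\mik R\mik 2^J$. Given $\zeta>0$, write $x=\tau u+v$ as in the definition of $K_R$, with $\tau+R\|v\|\mik K_R(x)+\zeta$. Since $K_{R/2}(x)\mik\tau+R\|v\|/2$, we have
\[R\|v\|\mik2\big(K_R(x)-K_{R/2}(x)\big)+2\zeta.\]
Using Step 2 and letting $\zeta\to0$, we get
\[\Psi_R(x)\mik(1+3\delta/4)K_R(x)+4\big(K_R(x)-K_{R/2}(x)\big).\]
We average this over $R=2,4,\dots,2^J$. The last term telescopes, so Minkowski's inequality and \eqref{eq_top} give
\[\big(N(Qx)^s+N(Q'x)^s\big)^{1/s}\mik(1+3\delta/4)N(x)+\frac4JK_{2^J}(x)\mik(1+\delta)N(x).\]
This is (b).
\end{proof}

\begin{prop}\label{cotype}
Some block sequence in $X$ satisfies a lower $q$-estimate for some $q<\infty$.
\end{prop}
\begin{proof}
Fix $t\in\nn$ with $2^t\meg(4D)^s$, and $\delta>0$ with $(1+\delta)^t\mik2$. Call a finite block sequence $y_1,\dots,y_k$ \emph{good} if, for all scalars $b_i$ and every partition of $[1,k]$ into $2^t$ possibly empty sets, one of the sets $A$ satisfies
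\[\Big\|\sum_{i\in A}b_iy_i\Big\|\mik\frac12\Big\|\sum_{i=1}^kb_iy_i\Big\|.\]
Suppose that $Y$ carries an $(\cF,\delta)$-concave norm. Then every $\cF$-admissible block sequence in $Y$ is good. Indeed, applying (b) through $t$ levels and then (a), we see that the $s$-th powers of the norms of the $2^t$ parts add up to at most $(2D)^s\|\sum_ib_iy_i\|^s$.

The good sequences with rational coordinates form a countable tree under end-extension. If this tree had no infinite branch, it would have a countable rank $\beta$. Take a family $\cF$ whose restriction to every infinite set has rank greater than $\beta$. Let $(y_i)$ be the basis of a block subspace given by Lemma \ref{concave}, with $\min\supp(y_1)>1$. The sequence $(y_i)_{i\in I}$ is good whenever $\{\min\supp(y_i)-1:i\in I\}\in\cF$. So the tree has rank greater than $\beta$, a contradiction.

Hence there is an infinite block sequence all of whose initial segments are good. Let $x_1,\dots,x_k$ be disjointly supported with respect to this sequence, with $\|x_1\|\meg\dots\meg\|x_k\|$, and let $x$ be their sum. By induction on $j$, among any $2^{tj}$ of these vectors there is one whose norm is at most $2^{-j}$ times the norm of their sum. Therefore $\|x_n\|\mik2n^{-1/t}\|x\|$ for all $n$. This gives a lower $q$-estimate with $q=2t$.
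\end{proof}

\section{Homogeneity}\label{sec_hom}
In this section $X$ has a $1$-unconditional basis, satisfies (S) with constant $D$, and does not contain $\ell_1$. We say that a family $\cF$ is \emph{$K$-tame} on a block subspace $Z$ if
\[\sum_j\|x_j\|\mik K\Big\|\sum_jx_j\Big\|\]
for every $\cF$-admissible sequence $(x_j)$ in $Z$. It is \emph{tame} on $Z$ if it is $K$-tame for some $K\meg1$.

For $M\meg1$ and a block subspace $Y$, let $\cL_M(Y)$ consist of all the sets
\[\{\max\supp(u_1),\dots,\max\supp(u_k)\},\]
where $k\meg0$ and $u_1,\dots,u_k$ is an $M$-$\ell_1$ block sequence in $Y$. This is a family. Indeed, if it contained all the initial segments of an infinite set, then compactness would produce an infinite $M$-$\ell_1$ sequence.

\begin{lem}\label{tame}
For every $M\meg1$, every block subspace contains a block subspace $Z$ on which $\cL_M(Z)$ is tame.
\end{lem}
\begin{proof}
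Inside the given block subspace choose $Y$ so that $r(\cL_M(Y))$ is minimal. All block subspaces of $Y$ then give the same rank. Let $\beta$ be such that
\[\omega^\beta\mik r(\cL_M(Y))<\omega^{\beta+1}.\]

\smallskip
\emph{Step 1.} Suppose that $r(\cF)<\omega^\beta$ and that $\cF$ is $K$-tame on $Z\subseteq Y$. We show that $\cF$ is $2MD$-tame on some block subspace of $Z$.

For $F=\{c_1<\dots<c_k\}\in\cF$, let $Q^F_j$ be the coordinate projection of $Z$ onto the span of its basis vectors supported in $(c_j,c_{j+1}]$, where $c_{k+1}=\infty$. Set
\[N(x)=\max\Big\{\|x\|,\ \sup_{F\in\cF}\sum_j\|Q^F_jx\|\Big\}.\]
Then $\|x\|\mik N(x)\mik K\|x\|$ on $Z$. Moreover, $\sum_j\|x_j\|\mik N(\sum_jx_j)$ for every $\cF$-admissible sequence in $Z$. Let $Z'\subseteq Z$ and $\rho$ be given by (S) for $N$. It suffices to show that $\rho\mik2M$.

Apply Lemma \ref{ptak} to $\cA=\cL_M(Z')$ and $\cF$, with $\delta=1/K$. We obtain weights $b_l$ and an $M$-$\ell_1$ sequence $(u_l)$ in $Z'$ with $u_l$ supported in $(a_{l-1},a_l]$. Let $x=\sum_lb_lu_l$, so that $1/M\mik\|x\|\mik1$. For $F\in\cF$, the sum $\sum_j\|Q^F_ju_l\|$ is at most $1$ if $F$ misses $(a_{l-1},a_l]$, and it is at most $K$ in any case. Hence $N(x)\mik2\mik2M\|x\|$, as required.

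\smallskip
\emph{Step 2.} We show that if $r(\cF)\mik\omega^\beta$, then every block subspace of $Y$ contains one on which $\cF$ is tame.

We use induction on $r(\cF)$, the case $r(\cF)=0$ being trivial. Otherwise each $\cF^a$ has smaller rank than $\cF$. By the inductive assumption and Step 1, the given block subspace contains block subspaces $Y_1\supseteq Y_2\supseteq\cdots$ such that $\cF^a$ is $2MD$-tame on $Y_a$. Let $x_1,\dots,x_k$ be an $\cF$-admissible sequence of nonzero vectors in a diagonal subspace. By Fact \ref{diagonal}, there is $a$ such that $x_2,\dots,x_k$ is an $\cF^a$-admissible sequence in $Y_a$. So $\cF$ is $(2MD+1)$-tame on the diagonal subspace.

\smallskip
Finally, $r(\cL_M(Y))<\omega^\beta k$ for some $k\in\nn$. Let $\cG$ be given by Lemma \ref{cutting}. By Step 2 it is $K$-tame, for some $K$, on a block subspace $Z\subseteq Y$. Then $\cL_M(Y)$ is $kK$-tame on $Z$, and hence so is its subfamily $\cL_M(Z)$.
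\end{proof}

\begin{prop}\label{homogeneous}
Every block subspace of $X$ contains an $\ell_1$-homogeneous block sequence.
\end{prop}
\begin{proof}
By Lemma \ref{tame}, there are block subspaces $Z_1\supseteq Z_2\supseteq\cdots$ of the given one such that $\cL_M(Z_M)$ is $K_M$-tame on $Z_M$ for each $M\in\nn$. Choose a block sequence $(w_n)$ with $w_n\in Z_n$. We verify the definition for $M\in\nn$.

Let $I_1<\dots<I_k$ be finite intervals, and let $(u_j)$ be an $M$-$\ell_1$ sequence with $u_j$ in the span of $(w_n)_{n\in I_j}$. Let $x$ be a combination of the $w_n$, and let $x_j$ be its part in the span of $(w_n)_{n\in I_j}$. For $j\meg M$, both $u_j$ and $x_j$ lie in $Z_M$. In particular, the numbers $c_j=\max\supp(u_j)$ with $j\meg M$ form a member of $\cL_M(Z_M)$.

For $j\meg M$ write $x_j=x'_j+x''_j$, with $x'_j$ supported in $[1,c_j]$ and $x''_j$ supported after $c_j$. Both parts lie in $Z_M$, because $c_j$ is the last coordinate of one of the $w_n$. The sequences $(x''_j)_{j\meg M}$ and $(x'_j)_{j>M}$ are $\cL_M(Z_M)$-admissible. The remaining vectors $x_1,\dots,x_{M-1}$ and $x'_M$ have norm at most $\|x\|$. Therefore
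\[\sum_{j=1}^k\|x_j\|\mik(2K_M+M)\|x\|.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the space contains neither $\ell_1$ nor an arbitrarily distortable subspace. By Lemma \ref{reduction}, it has a subspace $X$ which, after renorming, satisfies (S) and has a $1$-unconditional asymptotic $\ell_p$ basis. We must show that $p=\infty$.

Suppose that $p<\infty$. By Proposition \ref{cotype}, the basis of some block subspace satisfies a lower $q$-estimate with $q<\infty$. By Proposition \ref{homogeneous}, this block subspace contains an $\ell_1$-homogeneous block sequence. That sequence is unconditional and inherits the lower $q$-estimate. By Theorem \ref{criterion} its closed span is arbitrarily distortable, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
It is clear that (b) implies (a). Since $\ell_1$ is not distortable \cite{J}, a distortable space contains no copy of $\ell_1$, so (a) implies (c).

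A space with an asymptotic $c_0$ basis contains the spaces $\ell_\infty^n$ uniformly, so it does not embed into a space of finite cotype. Nor does it embed into a space with an asymptotic $\ell_p$ basis for $p<\infty$. Otherwise a perturbation argument would give a block sequence which is both asymptotic $c_0$ and asymptotic $\ell_p$. So Theorem \ref{main}, applied to the subspace in (c), yields (b).
\end{proof}

\section{Concluding Remarks}
For $1<p<\infty$, an $M$-$\ell_1$ block sequence in $\ell_p$ has length at most $M^{p/(p-1)}$. So the unit vector basis of $\ell_p$ is $\ell_1$-homogeneous, and the proof of Theorem \ref{criterion} recovers the theorem of Odell and Schlumprecht \cite{OS} that $\ell_p$ is arbitrarily distortable. It uses neither Schlumprecht's space nor the Mazur map.

The proof also shows why $\ell_1$ and $c_0$ are exceptional. In $\ell_1$ the numbers $\sigma_\ell$ of Lemma \ref{average} are bounded, so the orbits cannot be moved. In $c_0$ the second inequality of \eqref{eq_mass} fails: a vector may have many disjoint parts of full norm, and their orbits may differ. The vectors spanning the subspaces in Gowers' theorem have many such parts.

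Theorem \ref{main} does not determine which asymptotic $c_0$ spaces have bounded distortion. It shows that the classification of spaces of bounded distortion reduces, up to passing to subspaces, to that one class.

\end{document}
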